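# Finite-dimensional pointed Hopf algebras over solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic zero, every finite-dimensional pointed Hopf algebra with solvable group of group-likes is a cocycle deformation of a bosonized Nichols algebra. We also prove the Andruskiewitsch–Schneider generation conjecture for all groups with no nontrivial normal 2-subgroup. The main tool is the invariance of the third bialgebra cohomology under the Weyl groupoid.

## 1. Introduction

Let $\Bbbk$ be algebraically closed of characteristic $0$. Let $H$ be a finite-dimensional pointed Hopf algebra with group of group-likes $G$ and infinitesimal braiding $V$.

Andruskiewitsch and Schneider [AS] classified these $H$ when $G$ is abelian and all prime divisors of $|G|$ exceed $7$. They conjectured that every such $H$, for any $G$, is generated by group-like and skew-primitive elements.

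**Previous results.**

- For all abelian $G$, Heckenberger [H] classified the possible $V$, and Angiono [A] proved the conjecture. Angiono and García Iglesias [AG] proved that $H$ is a cocycle deformation of $\mathfrak B(V)\#\Bbbk G$.
- Andruskiewitsch, Heckenberger and Vendramin [AHV] extended these results to groups of odd order. Their work and [H, HV1, HV2] determine the possible $V$ for all solvable $G$.
- For non-diagonal $V$, generation and liftings have been treated one family at a time. See [GG, GM, GV1, GV2] for several simple $V$, [ALS] for the folded families, and [ASa, AGu] for three braidings of rank two.

**New results.**

**Theorem A.** *If $G$ is solvable, then $H$ is generated by group-like and skew-primitive elements, and $H$ is a Hopf $2$-cocycle deformation of $\mathfrak B(V)\#\Bbbk G$.*

Thus the finite-dimensional pointed Hopf algebras over a solvable group $G$ are exactly the cocycle deformations of the algebras $\mathfrak B(V)\#\Bbbk G$ for which every component of $V$ (see §3) occurs in [H, HV1, HV2, AHV]. By Burnside's theorem this covers all pointed Hopf algebras whose dimension has at most two prime divisors.

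**Theorem B.** *$H$ is generated by group-like and skew-primitive elements whenever*

$(*)$ *every non-solvable subnormal subgroup of $G$ has centre of odd order.*

Condition $(*)$ holds for solvable groups. It also holds if $O_2(G)=1$, since subnormal $2$-subgroups lie in $O_2(G)$. So Theorem B covers all almost simple groups, without needing to know their finite-dimensional Nichols algebras.

We do not write down the deformed relations, and we do not settle the conjecture for groups violating $(*)$.

**Method.** We deform $H$ through coquasi-bialgebras. The obstructions lie in a cohomology group that is invariant under reflections, and this reduces the problem to relations involving at most two simple summands of $V$. Related cohomological approaches to liftings are [MW, AKM, AAM]. The link between rigidity and generation is due to Meir [M].

## 2. Cohomology and reflections

In this section $\Bbbk$ may be any algebraically closed field in which $|G|\neq0$.

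### 2.1. Notation

Let $\mathcal C$ be the semisimple category of Yetter–Drinfeld modules over $G$, with braiding $c$. The *twist* $\vartheta$ sends $v\in X_g$ to $g\cdot v$, and $\vartheta_{X\otimes Y}=c^2(\vartheta\otimes\vartheta)$. On a simple object $X$ it is a scalar $q_X=q_{X^*}$.

We say that $X$ *centralizes* $Y$ if $c^2=\mathrm{id}$ on $X\otimes Y$. Their supports then commute elementwise. If $\dim Y=1$ and $X$ is simple, $c^2$ is a scalar $\langle Y,X\rangle$ on $Y\otimes X$. This scalar is multiplicative in $X$, and $\langle Y,Y\rangle=q_Y^2$.

Let $M=(M_1,\dots,M_\theta)$ be a tuple of simple objects, with sum $V$ and twists $q_i$. Assume that $B=\mathfrak B(V)$ is finite-dimensional. Grade $B$ by $\mathbb Z^\theta$ with $\deg M_i=\alpha_i$, and write $|d|$ for the sum of the coordinates of $d$. Put $B_j=\mathfrak B(M_j)$, and let
$$\mathrm{Rel}=\mathrm{Rel}(M)=\mathrm{Tor}_2^B(\Bbbk,\Bbbk)$$
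be the object of minimal relations. For $j\ne k$, let $m_{jk}$ be the largest $m$ with $(\mathrm{ad}\,M_j)^m(M_k)\ne0$. If $\dim M_j=1$, then $B_j=\Bbbk[y]/(y^{e_j})$, and we call $e_j$ the *height*.

**Lemma 1.**

1. *The twist on $\mathrm{Rel}_d$ is $\prod_j q_j^{d_j}$.*
2. *For $j\neq k$, the object $\mathrm{Rel}_{n\alpha_j+\alpha_k}$ embeds in $B_j^n\otimes M_k$, and it vanishes unless $1\le n\le m_{jk}+1$. If $\dim M_j=1$, it vanishes unless $n=m_{jk}+1<e_j$.*

*Proof.* (1) (Compare [F].) In the quotient of $T(V)$ by the relations of degree $<|d|$, the object $\mathrm{Rel}_d$ consists of primitive elements. So the squared antipode $\mathcal S^2$ fixes it. Both $f=\mathcal S^2$ and $f=\vartheta$ satisfy $f\circ m=m\circ c^2\circ(f\otimes f)$, where $m$ is the product. Hence $\vartheta\mathcal S^{-2}$ is an algebra automorphism, and it equals $q_j$ on $M_j$.

(2) In the free product $B_j*T(M_k)$, the part of degree one in $M_k$ is $\tilde L\otimes B_j$, where $\tilde L=\mathrm{ad}\,B_j(M_k)\cong B_j\otimes M_k$. The corresponding part of $\mathfrak B(M_j\oplus M_k)$ is $L\otimes B_j$, where $L=\tilde L/Z$ is the image of $\tilde L$. Therefore
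$$\mathrm{Rel}_{n\alpha_j+\alpha_k}=Z_n/\mathrm{ad}\,M_j(Z_{n-1}).$$
We have $Z_0=0$ and $Z_n=\tilde L_n$ for $n>m_{jk}$. If $\dim M_j=1$, each nonzero $\tilde L_n$ is simple, so $Z_n=0$ for $n\le m_{jk}$. The claims follow. ∎

### 2.2. The complex

Let $A=B\#\Bbbk G$. Write $E^\bullet(M)$ or $E_G^\bullet(V)$ for the cohomology of the *full* Gerstenhaber–Schack bicomplex [GS]
$$\mathrm{Hom}(A^{\otimes a},A^{\otimes b}),\qquad a,b\ge0 .$$
By [T], this is $\mathrm{Ext}^\bullet(A,A)$ in Hopf bimodules, that is, $\mathrm{Ext}^\bullet(\Bbbk,\Bbbk)$ in Yetter–Drinfeld modules over $A$. A cochain has *weight* $\delta$ if it lowers degrees by $\delta$. We use the same term for the total degree.

The bicomplex consists of the Hopf bimodule maps from the bar resolution of $A$ to its cobar resolution. Replace $\otimes$ by $\otimes_{\Bbbk G}$ in the first resolution and by $\Box_{\Bbbk G}$ in the second. Since $\Bbbk G$ is semisimple and cosemisimple, these remain resolutions by projective bimodules and injective bicomodules. Comparing one variable at a time gives a quasi-isomorphic subcomplex
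$$C^{a,b}=\mathrm{Hom}_{\mathcal C}(B^{\otimes a},B^{\otimes b}),$$
with the braided Hochschild and Cartier differentials (compare [MW, AKM]).

Filter $C$ by the total degree of the source. In the associated graded complex the outer actions and coactions become trivial. We obtain a weight-preserving spectral sequence
$$\mathrm{Hom}_{\mathcal C}\big(\mathrm{Tor}_a^B(\Bbbk,\Bbbk),\mathrm{Cotor}^b_B(\Bbbk,\Bbbk)\big)\ \Longrightarrow\ E^{a+b}(M).\tag{1}$$
In total degree three its terms are
$$\mathrm{Hom}(\mathrm{Tor}_3,\mathbf 1),\quad \mathrm{Hom}(\mathrm{Rel},V),\quad \mathrm{Hom}(V,\mathrm{Rel}(M^*)^*),\quad \mathrm{Hom}(\mathbf 1,\mathrm{Cotor}^3).$$
This has the following consequence.

**(W)** If $E^3(M)_\delta\ne0$, then $\delta\neq0$. If moreover $\delta$ has coordinates of both signs, there are $i$ and $d\ge0$ with $d_i=0$ and $|d|\ge2$ such that either

- $\delta=d-\alpha_i$ and $M_i\hookrightarrow\mathrm{Rel}(M)_d$, or
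- $\delta=\alpha_i-d$ and $M_i^*\hookrightarrow\mathrm{Rel}(M^*)_d$.

We will also change the group. Let $N=\langle\operatorname{supp}V\rangle$, which is normal in $G$, and let $\bar N$ be its image in $GL(V)$. Then
$$E_G(V)\subseteq E_N(V)\subseteq E_{\bar N}(V).\tag{2}$$
Indeed, the complex $C$ for $G$ consists of the $G$-invariants of the complex for $N$. The kernel of $N\to\bar N$ is central. The complex for $\bar N$ splits according to the element of this kernel by which a cochain shifts $N$-degrees, and the complex for $N$ is the identity summand.

### 2.3. Reflections

The reflected tuple $R_jM$ has entries $M_j^*$ and $(\mathrm{ad}\,M_j)^{m_{jk}}(M_k)$ for $k\ne j$. Put $s_j\alpha_j=-\alpha_j$ and $s_j\alpha_k=\alpha_k+m_{jk}\alpha_j$. Reflections preserve $\dim B$ and define a Weyl groupoid with a finite root system [HS2].

By [HS1, BLS], the bosonizations of $\mathfrak B(M)$ and $\mathfrak B(R_jM)$ have equivalent categories of Yetter–Drinfeld modules. The equivalence is partial dualization along $B_j$. It preserves the unit object. It also preserves gradings, when the entries of $R_jM$ have degrees $s_j\alpha_k$. Hence
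$$E^\bullet(M)_\delta\cong E^\bullet(R_jM)_{s_j\delta}.\tag{3}$$

The Hopf maps $B_j\hookrightarrow B\twoheadrightarrow B_j$ induce a *restriction* $E^\bullet(M)_{n\alpha_j}\to E^\bullet(M_j)_n$. Consider the following condition, in which $i=k$ is allowed.

**(L)** For $i\ne j$ and $k\neq j$, the object $M_i$ embeds in no $\mathrm{Rel}_{n\alpha_j}$ and in no $\mathrm{Rel}_{n\alpha_j+\alpha_k}$.

**Proposition 2.** *Suppose that (L) holds for all iterated reflections of $M$, including $M$, and for their duals.*

1. *If $E^3(M)_\delta\ne0$, some sequence of reflections carries $\delta$ to $n\alpha_j$ with $n>0$.*
2. *The restriction $E^3(M)_{n\alpha_j}\to E^3(M_j)_n$ is injective for all $n$ and $j$.*

*Proof.* (1) Suppose that $\delta$ has coordinates of both signs. We treat the case $\delta=d-\alpha_i$ of (W). The other case is the same, using $-\delta$ and duals.

Apply the longest element of the parabolic subgroupoid on the vertices other than $i$, one reflection at a time. The $i$-th coordinate of $\delta$ stays $-1$. At the end, $\alpha_i$ has become a positive root and every other simple root a negative root, so $\delta\le0$.

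Hence the property "$\delta+\alpha_i$ is nonzero and nonnegative" holds just before some reflection $s_j$, with $j\ne i$, and fails just after it. Just before this reflection, (3) and (W) give $\delta=d-\alpha_i$ with $M_i\hookrightarrow\mathrm{Rel}_d$ for the current tuple.

The reflection changes only the $j$-th coordinate, so there are two possibilities.

- The new weight is $-\alpha_i$. Then $d=d_j\alpha_j$.
- The new weight has two negative coordinates. By (W), its positive part $d-d_j\alpha_j$ is then $0$ or a simple root.

Both contradict (L).

So $\delta\geq0$ or $\delta\le0$, and the same holds after any sequence of reflections. The longest element reverses the sign of $\delta$. At a reflection $s_j$ where the sign changes, $\delta$ is a multiple of $\alpha_j$, and this multiple is positive on one side.

(2) On the associated graded complexes, restriction is a split surjection. For $n>0$, the spectral sequence of its kernel has degree-three term
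$$\bigoplus_{k\ne j}\mathrm{Hom}(\mathrm{Rel}_{n\alpha_j+\alpha_k},M_k),$$
which vanishes by (L). The case $n<0$ is dual, and weight $0$ does not occur. ∎

## 3. Classification results used

From now on $\operatorname{char}\Bbbk=0$. Decompose $V=\bigoplus M_i$ into simple objects over $N=\langle\operatorname{supp}V\rangle$. Finite dimension forces $q_i\ne1$.

Call $i\neq j$ *adjacent* if $M_i$ does not centralize $M_j$. For a connected component $K$ of this graph, let $N_K$ be the group generated by its supports. The supports of the other components commute with $N_K$ and act by scalars on each $M_i$ with $i\in K$. So these $M_i$ are simple over $N_K$.

There are three kinds of component:

- *diagonal*: $N_K$ is abelian, so all its vertices are one-dimensional;
- *HV*: $N_K$ is non-abelian and $|K|\geq2$;
- *exceptional*: $N_K$ is non-abelian and $K=\{i\}$. We then write $N_i$ for $N_K$.

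Reflections and duality preserve $N$, the components, and the groups $N_K$.

**(F0)** [AKM] If $U$ is a Yetter–Drinfeld module over a finite abelian group and $\dim\mathfrak B(U)<\infty$, then $\mathrm{Hom}(\mathrm{Rel}(U),U)=0$.

**(F1)** [AHV] If $i$ is exceptional and $N_i$ is solvable, then $M_i$ is one of the following braided vector spaces. The subscript is the dimension of the Nichols algebra. The presentations are recorded in [GG, GV1, HLV]. The first four rows have constant cocycle $-1$.

| space | rack | twist | degrees of minimal relations |
|---|---|---|---|
| $V_{12}$ | transpositions in $S_3$ | $-1$ | 2 |
| $V_{72}$ | tetrahedron | $-1$ | 2; one of degree 6 |
| $V_{1280}$ | $\mathrm{Aff}(5,2)$, $\mathrm{Aff}(5,3)$ | $-1$ | 2; one of degree 4 |
| $V_{326592}$ | $\mathrm{Aff}(7,3)$, $\mathrm{Aff}(7,5)$ | $-1$ | 2; one of degree 6 |
| $V_{576}$ | transpositions (two cocycles) or 4-cycles in $S_4$ | $-1$ | 2 |
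| $V_{5184}$ | tetrahedron | $q$ of order 3 | 2, 3; one of degree 6 |

By Lemma 1, all these relations have twist $1$, except that the quadratic relations in the last row have twist $q^2$. In particular, $\mathrm{Hom}(\mathrm{Rel}(M_i),M_i)=0$ throughout the table.

The next facts concern an HV component. They are read from the characteristic-zero lists in [HV1] (pairs of types $\Gamma_2,\Gamma_3,\Gamma_4,T$) and [HV2] (skeletons $\alpha,\gamma,\delta,\varepsilon,\varphi_4,\beta_3',\beta_3''$).

**(F2)** Every vertex has twist $-1$, except possibly for one-dimensional vertices $k$ with $q_k$ of order $6$. Such a vertex satisfies $\langle M_k,M_j\rangle=q_k^{-1}$ for each neighbour $j$. Always $m_{jk}\le3$, and $m_{jk}\le2$ if $q_j=q_k=-1$.

**(F3)** A vertex of dimension $>1$ is two-dimensional of diagonal type, or $V_{12}$, or $V_{72}$, or the four-dimensional vertex of a $\Gamma_4$ pair. The last is a $\Gamma_2$ pair over the group generated by its own support, and it has no one-dimensional neighbour. In all four cases the minimal relations have even degree; for $\Gamma_2$ pairs see [ALS].

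**(F4)** Suppose that two adjacent vertices have twist $-1$ and that their supports generate a non-abelian group. Over that group they form a pair $\{P,Q\}$ of the following kind.

The object $P$ has a homogeneous basis $x$, $x'=g\cdot x$, with $g\in\operatorname{supp}Q$, and braiding matrix $\left(\begin{smallmatrix}-1&r\\ r&-1\end{smallmatrix}\right)$. The elements $g^2$ and $\deg(xx')$ are central. If they act on $P$ and $Q$ by $t$ and $u$ respectively, then
$$tu=-r^{-1}.\tag{4}$$
The possibilities are:

- $\Gamma_2$: here $r^2=1$ and $\dim Q=2$, and either vertex can serve as $P$.
- $\Gamma_3$: here $r^3=-1$ and $Q=V_{12}$.
- $\Gamma_4$: here $r^2=-1$, $\operatorname{supp}Q=\langle\epsilon\rangle g$ and $\operatorname{supp}P=\{h,\epsilon^{-1}h\}$. The element $\epsilon$ has order $4$ and commutes with $h$, and $g\epsilon g^{-1}=\epsilon^{-1}$, $ghg^{-1}=\epsilon^{-1}h$.

In the last two cases no third vertex of the component has twist $-1$.

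For comparison with [HV1], equation (4) is the condition $\rho(\epsilon h^2)\sigma(\epsilon g^2)=1$ for $\Gamma_2$. For $\Gamma_3$ it is $\rho(z^2)\sigma(\epsilon g^2)=1$, or $\rho(z^2)\sigma(g^2)=1$ when $P$ has central support. For $\Gamma_4$ it is $\rho(\epsilon)=\rho(g^2)\sigma(\epsilon^{-1}h^2)$.

## 4. Verification of (L)

**Proposition 3.** *If $G$ satisfies $(*)$, then (L) holds over $N$ for all iterated reflections of $M$ and their duals.*

*Proof.* The facts of §3 apply to all these tuples, so it suffices to treat $M$. Suppose that $M_i\hookrightarrow\mathrm{Rel}_d$ violates (L). Lemma 1 gives
$$\prod_l q_l^{d_l}=q_i\ne1.$$
By (F0), the supports of the vertices occurring in $d$ generate a non-abelian group.

**Case 1: $d=n\alpha_j$.** By (F3), $j$ must be exceptional. Then $M_i$ centralizes $M_j$ and lies in $M_j^{\otimes n}$. Hence $\operatorname{supp}M_i\subseteq Z(N_j)$, and $M_i$ centralizes itself.

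It follows that $q_i=-1$ and that $Z(N_j)$ has even order. Since $N_j\trianglelefteq N\trianglelefteq G$, condition $(*)$ makes $N_j$ solvable. But no relation in (F1) has twist $-1$.

In the remaining cases $d=n\alpha_j+\alpha_k$.

**Case 2: $j$ and $k$ are not adjacent.** Then $n=1$ and $q_i=q_jq_k$, so $i\ne k$. By symmetry we may assume $q_j\ne-1$.

Suppose that $j$ is exceptional. Take $gh\in\operatorname{supp}M_i$ with $g\in\operatorname{supp}M_j$ and $h\in\operatorname{supp}M_k$. Both $gh$ and $h$ commute with $N_j$, so $g$ is central in $N_j$. This is impossible, because the conjugates of $g$ generate the non-abelian group $N_j$.

Hence $\dim M_j=1$ by (F2), and $\langle M_j,M_i\rangle=q_j^2\ne1$. So $i$ is adjacent to $j$. In an HV component, (F2) would give $q_j^3=1$, which is false. In a diagonal component, $M_i\cong M_j\otimes M_k$ is one-dimensional, so $M_k$ is too, contrary to (F0).

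From now on $j$ and $k$ are adjacent. By (F0) they lie in an HV component.

**Case 3: $\dim M_j=1$.** By (F2), $m_{jk}=1$. Lemma 1 gives $n=2<e_j$, so $q_j$ has order $6$. Then $\langle M_j,M_i\rangle=q_j^3\notin\{1,q_j^{-1}\}$, contrary to (F2).

**Case 4: $\dim M_j>1$ and $q_k=\zeta$ has order $6$.** Here $1\le n\le4$, $q_i=(-1)^n\zeta$, and $\langle M_k,M_i\rangle=\zeta^{2-n}$.

- If $n$ is odd, then $i$ lies in the same component and $q_i$ has order $3$. This contradicts (F2).
- If $n=4$, then $\zeta^{-2}$ is none of the permitted values $1,\zeta^{-1},\zeta^2$.
- If $n=2$, then $M_j$ is $V_{12}$ or $V_{72}$, by (F0) and (F3). No degree occurring in $B_j^2$ commutes with all of $\operatorname{supp}M_j$. So $i$ is adjacent to $j$ and has non-central support, while $q_i=\zeta$. This contradicts (F2).

**Case 5: $\dim M_j>1$ and $q_k=-1$.** Then $n$ is even and at most $3$, so $n=2$ and $q_i=-1$. We are in the situation of (F4), and we work over the group considered there.

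The object $\mathfrak B^2(P)$ is a sum of one-dimensional objects $Y$.

- If $r^2=1$, it is spanned by $xx'=r\,x'x$, on which $g$ acts by $t/r$. By (4), $q_Y=1$ and $\langle Y,Q\rangle=-1$.
- If $r^2\ne1$, the summands are spanned by $xx'\pm x'x$, on which $g$ acts by $\pm t$. By (4), $q_Y=r^2$ and $\langle Y,Q\rangle=\mp r^{-1}$.

So $Y\otimes Q$ has twist $1$ in the first case and $\pm r$ in the second. This twist is never $-1$, which excludes $M_j=P$, and with it type $\Gamma_2$.

Thus $M_j=Q$ and $M_k=P$, in type $\Gamma_3$ or $\Gamma_4$. By (F4), either $i=k$, or $M_i$ centralizes $P$ and $Q$.

In type $\Gamma_3$, the braiding has eigenvalues $-\eta,-\eta^2$ on $\mathfrak B^2(Q)$, where $\eta$ has order $3$. Hence
$$q_X\ne1\quad\text{for every simple }X\subseteq\mathfrak B^2(V_{12}).\tag{5}$$

Suppose that $i=k$. If $r^2\neq1$, then $\langle Y,Q\rangle^2\ne1$, so $P$ does not embed in $Q\otimes Q\otimes P$. If $r^2=1$, then $Q=V_{12}$ and $P$ centralizes itself, so $P\otimes P^*$ has twist $1$. An embedding $P\hookrightarrow X\otimes P$ would give $X\hookrightarrow P\otimes P^*$, contrary to (5).

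Suppose that $M_i$ centralizes $P$ and $Q$. In type $\Gamma_3$, we get $P\hookrightarrow X^*\otimes M_i$ for some $X$ as in (5). This gives $-1=-q_X$, a contradiction. In type $\Gamma_4$, all degrees in $Q\otimes Q\otimes P$ have the form $\epsilon^ag^2h$. Conjugation by $g$ replaces $a$ by $-a-1$, so none of them commutes with $g$. This is again a contradiction. ∎

## 5. The cohomology theorem and rank one

**Lemma 4.** *If $M_j$ is one-dimensional, $V_{12}$ or $V_{72}$, then $E^3(M_j)_n=0$ for $n>0$.*

*Proof.* The relations have twist $1$. By (1), it suffices to show that $\mathrm{Tor}_3$ does not contain $\mathbf 1$.

If $\dim M_j=1$, then $\mathrm{Tor}_3=M_j^{\otimes(e_j+1)}$ has twist $q_j\ne1$.

For $V_{12}$, $\mathrm{Tor}_3$ is concentrated in degree $3$ [SV]. A product of three transpositions is never trivial.

For $V_{72}$, the unit object can occur in $M_j^{\otimes n}$ only if $6\mid n$. Indeed, the support maps to a generator of $A_4/[A_4,A_4]$, and the cube of each element of the support acts by $-1$.

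The defining relations are the squares of the generators $a,b,c,d$, together with
$$ab+bc+ca,\quad ac+cd+da,\quad ad+db+ba,\quad bd+dc+cb,\quad (cba)^2+(bac)^2+(acb)^2 .$$
They imply $bab=aba$ and $cbc=bcb$. For the degree-lexicographic order with $a<b<c<d$, the leading words are
$$a^2,\ b^2,\ c^2,\ d^2,\ ca,\ da,\ db,\ dc,\ bab,\ cbc,\ cbacba .$$
The numbers of words avoiding these, by length, are $1,4,8,11,12,12,11,8,4,1$. Their sum is $72$, so we have a Gröbner basis.

By Anick's resolution [An], $\mathrm{Tor}_3$ occurs only in the lengths of overlaps of two leading words. These lengths are at most $5$ or lie between $7$ and $11$. None is divisible by $6$. ∎

**Theorem 5.** *Assume $(*)$, and work over $N$. Then $E^3(M)_\delta=0$ unless $\delta=n\alpha_i$ with $i$ exceptional. In that case $E^3(M)_\delta$ injects into $E^3(M_i)_n$.*

*Proof.* Reflections preserve $\mathbb Z\alpha_i$ for exceptional $i$. By (3) and Propositions 2 and 3, it suffices to show that $E^3(M_j)_n=0$ for $n>0$ and every non-exceptional vertex $j$ of a reflected tuple. We proceed in stages.

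Lemma 4 covers one-dimensional vertices, and so proves the theorem for diagonal type. By (2), this covers two-dimensional vertices.

Hence the theorem holds for $\Gamma_2$ pairs, whose reflections are again $\Gamma_2$ pairs. By (2), this covers the four-dimensional vertex of type $\Gamma_4$.

Lemma 4 covers the remaining vertices in (F3). ∎

**Lemma 6.** *If $U$ is $V_{1280}$ or $V_{326592}$, then $E^3(U)_n=0$ for $n>0$.*

*Proof.* We use the degeneration to diagonal type in positive characteristic from [HMV].

Let $p=5$ or $7$ respectively, and put $\ell=p-1$. By (2) we may work over the group
$$\Gamma=\langle\tau\rangle\rtimes\langle g\rangle\cong\mathbb F_p\rtimes\mathbb F_p^\times,\qquad g\tau g^{-1}=\tau^w,$$
where $w$ generates $\mathbb F_p^\times$. Then $U$ is induced from the character $g\mapsto-1$.

*Step 1: degeneration.* The standard basis of $U$ and the group $\Gamma$ generate a graded Hopf order of $\mathfrak B(U)\#\Bbbk\Gamma$ over $\mathbb Z_{(p)}$. Reduce this order to $F=\overline{\mathbb F}_p$. Then filter it by the powers of the nilpotent Hopf ideal generated by $U$ and $\tau-1$.

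The associated graded Hopf algebra is $R\#F\langle g\rangle$. Here $R$ is generated by a two-dimensional space $W$ of primitives, spanned by the classes $y$ of $\tau-1$ and $x$ of a basis vector of $U_g$. Their group degrees are $1$ and $g$, and $g$ acts on them by $w$ and $-1$.

Give $y$ and $x$ the degrees $(1,0)$ and $(0,1)$. The second coordinate is the original grading. A line of degree $(a,b)$ has twist $(-1)^bw^{ab}$. It is the unit object exactly when $(a,b)\in\ell\mathbb Z^2$.

We compute reflections by the usual rule: $m_{jk}$ is the least $m$ with $m+1=e_j$ or $q_j^m\langle M_j,M_k\rangle=1$. The height $e_j$ is the order of $q_j$, or $p$ if $q_j=1$. The positive roots of $W$, with their heights as subscripts, are as follows.

For $p=5$:
$$(0,1)_2,\ (1,1)_4,\ (3,2)_2,\ (2,1)_5,\ (5,2)_2,\ (3,1)_4,\ (4,1)_2,\ (1,0)_5 .$$
For $p=7$:
$$\begin{gathered}(0,1)_2,\ (1,1)_3,\ (2,1)_6,\ (5,2)_3,\ (8,3)_2,\ (3,1)_7,\\ (10,3)_2,\ (7,2)_3,\ (4,1)_6,\ (5,1)_3,\ (6,1)_2,\ (1,0)_7 .\end{gathered}$$
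The product of the heights is $p\dim\mathfrak B(U)=\dim R$. Hence $R=\mathfrak B(W)$.

*Step 2: cohomology of $W$.* All weights in (1) lie in $\ell\mathbb Z^2$. So a violation of (L) requires $i=k$ and $d=n\alpha_j+\alpha_k$, with $\ell\mid n$ and $n=m_{jk}+1<e_j$. This forces $e_j=p$. But then $m_{jk}=p-1$, a contradiction. Thus Proposition 2 applies.

For a root of height $e$, the positive-weight terms of total degree three in rank one have weights $e\pm1$. Each has dimension at most one. Since $e=p$ or $1<e\mid\ell$, divisibility by $\ell$ leaves only $e=p$ and weight $\ell$. So the part of $E^3(W)$ with positive second coordinate has dimension at most $1$, and that coordinate is $\ell$.

Next take either root $\beta=(\ell/2\pm1,1)$, which has height $\ell$, and reflect until it is simple. In weight $\ell\beta$, the power relation gives a nonzero term of (1) in total degree two. There are no terms in total degree one or three, by Lemma 1(2) and the rank-one description just given. So the part of $E^2(W)$ with second coordinate $\ell$ has dimension at least $2$. Also $E^1(W)=0$.

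*Step 3: semicontinuity.* Fix a weight $n>0$ for the original grading. Let $h^i$ be the dimension of the $i$-th cohomology, and $r^i$ the rank of the $i$-th differential, in the full complex of $\mathfrak B(U)\#\Bbbk\Gamma$. Use bars for $\mathfrak B(W)\#F\langle g\rangle$.

The cochain spaces have equal dimensions, and $\bar r^i\le r^i$. Hence $h^3\le\bar h^3=0$ for $n\ne\ell$.

For $n=\ell$, the equality $\bar h^1=0$ forces $\bar r^1=r^1$. Therefore
$$\bar h^3-h^3\ \ge\ r^2-\bar r^2\ =\ \bar h^2-h^2 .$$
By (1) and (F1), $h^2\le\dim\mathrm{Rel}_\ell=1$. Since $\bar h^2\geq2$ and $\bar h^3\le1$, we get $h^3=0$. ∎

For the last two rows of (F1) we use flatness in place of vanishing.

**Lemma 7.** *Let $M_i$ be $V_{576}$ or $V_{5184}$. Let $\mathcal R\subset T(M_i)$ be a graded subobject of minimal relations, spanned in degree three by the cubes of the generators in the second case. For every $N_i$-invariant linear form $\lambda$ on $\mathcal R$, the algebra*
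$$\mathcal E_\lambda=T(M_i)[\hbar]\big/\big(r-\lambda(r)\hbar^{\deg r}: r\in\mathcal R\text{ homogeneous}\big)$$
*is free over $\Bbbk[\hbar]$.*

*Proof.* The algebra is graded and $\mathcal E_\lambda/(\hbar)=B_i$. So it suffices to show that the fibre at $\hbar=1$ has dimension $\dim B_i$.

For $V_{576}$, this is the known result that these deformed quadratic algebras give cleft objects for all invariant parameters [GV2]; see also [GM].

For $V_{5184}$ we use the presentation in [HLV, Proposition 36]. The quadratic relations have twist $\neq1$, and some element of $N_i$ acts on $M_i$ by $-1$. Hence $\lambda$ vanishes in degrees two and three.

So we may assume that the relation $z$ of degree six is $N_i$-invariant. Its group degree is that of its monomial $a^2bcb^2$. Since $g_bg_c=g_ag_b$, this degree is $g_a^3g_b^3$, which acts trivially on $M_i$.

Modulo the lower relations, $z$ is primitive, and so are the commutators $[x,z]$ for $x\in M_i$. Dividing by these commutators gives a graded Hopf algebra $\hat B$ in which $z$ is a nonzero central primitive element, with $\hat B/(z)=B_i$. In characteristic zero, $\Bbbk[z]$ is a polynomial Hopf subalgebra, and the connected graded Hopf algebra $\hat B$ is free over it. Hence $\dim\hat B/(z-\lambda(z))=\dim B_i$. ∎

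## 6. Proofs of the main theorems

### 6.1. The gauge procedure

Suppose that $\operatorname{gr}H=A=\mathfrak B(V)\#\Bbbk G$. Split the coradical filtration to identify $H$ with $A$ as a vector space, preserving unit and counit. Regard $H$ as a coquasi-bialgebra with trivial associator.

We allow two normalized operations. The first is a change of coordinates $\mathrm{id}+(\text{positive weights})$. The second is a gauge transformation by $\gamma=\varepsilon\otimes\varepsilon+(\text{positive weights})$. It replaces the product $m$ and the associator $\omega$ by
$$\gamma*m*\gamma^{-1},\qquad(\varepsilon\otimes\gamma)*\gamma(\mathrm{id}\otimes m)*\omega*\gamma^{-1}(m\otimes\mathrm{id})*(\gamma^{-1}\otimes\varepsilon).\tag{6}$$

Suppose that the current structure $(\omega,m,\Delta)$ agrees with that of $A$ in weights $<n$. Take the weight-$n$ parts of the pentagon, quasi-associativity, compatibility and coassociativity axioms. With the usual signs, they say that $(\omega_n,m_n,\Delta_n)$ is a normalized $3$-cocycle in bidegrees $(3,0),(2,1),(1,2)$. Call its class
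$$\xi_n\in E_G^3(V)_n .$$

Cochains of bidegree $(0,b)$ never have positive weight. So if $\xi_n=0$, the cocycle is the coboundary of a normalized cochain in bidegrees $(2,0)$ and $(1,1)$. The corresponding gauge transformation and change of coordinates remove the terms of weight $n$.

Weights of $3$-cochains are bounded. Therefore, if each successive class $\xi_n$ vanishes, $H$ is isomorphic to a gauge transform $A^\gamma$. Both associators are then trivial, so $\gamma$ is a Hopf $2$-cocycle by (6).

### 6.2. Proof of Theorem B

We show that every finite-dimensional connected coradically graded Hopf algebra $R$ in $\mathcal C$ is a Nichols algebra. Applying this to the diagram of $H$ proves the theorem. We use induction on $\dim R-\dim R^1$.

Suppose that $R$ is not a Nichols algebra. Its graded dual $S$ is generated by $S^1$, and the graded object $U$ of primitives of $S$ strictly contains $S^1$.

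The graded Hopf algebra associated with the coradical filtration of $S$ has dimension $\dim R$ and degree-one part $U$. By induction it is $\mathfrak B(U)$.

Apply §6.1 to $S\#\Bbbk G$ and $A=\mathfrak B(U)\#\Bbbk G$. The original grading of $S$ gives a second grading, and we make all choices homogeneous for it. Decompose $U=\bigoplus M_i$ over the group generated by its support, with $M_i$ of second degree $a_i\geq1$.

By (2), the class $\xi_n$ lies in weights $\delta$ satisfying
$$\sum\delta_i=n>0,\qquad\sum a_i\delta_i=0 .$$
Such a $\delta$ is not a multiple of a simple root. So $\xi_n=0$ by Theorem 5. Hence $S\#\Bbbk G\cong A^\gamma$, compatibly with the second grading.

The proper Hopf subalgebra $\mathfrak B(S^1)\#\Bbbk G$ of $A$ remains a subalgebra of $A^\gamma$. It contains all elements of second degree at most $1$. But these elements generate $S\#\Bbbk G$, a contradiction. ∎

### 6.3. Proof of Theorem A

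By Theorem B, $\operatorname{gr}H=A=\mathfrak B(V)\#\Bbbk G$. We show that each class $\xi_n$ of §6.1 vanishes.

By (2) and Theorem 5, it suffices to treat the restriction of $\xi_n$ to each exceptional vertex $M_i$. By (F1) and Lemmas 4 and 6, only $V_{576}$ and $V_{5184}$ remain.

For these, $\mathrm{Hom}(\mathrm{Rel}(M_i),M_i)=0$. So by (1), taking the $(3,0)$-component embeds $E^3(M_i)_n$ in the Hochschild cohomology $H^3(B_i,\Bbbk)$. It therefore suffices to show that $\omega_n$ restricts to a Hochschild coboundary on $A_i=B_i\#\Bbbk N_i$.

The current structure was obtained from the Hopf algebra $H$. So some gauge transformation $\gamma=\sum\gamma_s$, with $\gamma_s$ of weight $s$, makes its associator trivial. Put $\gamma_\hbar=\sum\hbar^s\gamma_s$. Using the undeformed structure of $A_i$, define
$$x\star y=\gamma_\hbar(x_{(1)},y_{(1)})\,x_{(2)}y_{(2)} .$$
The terms $m_n$ and $\Delta_n$ do not contribute to the associator in (6) in weight $n$, because they are normalized. Hence
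$$(x\star y)\star z-x\star(y\star z)\equiv\hbar^n\,\omega_n(x_{(1)},y_{(1)},z_{(1)})\,x_{(2)}y_{(2)}z_{(2)}\pmod{\hbar^{n+1}}.\tag{7}$$
So $D=(A_i[\hbar]/(\hbar^n),\star)$ is an associative graded deformation of $A_i$, with $\deg\hbar=1$. Through $\Delta$ it is a right $A_i$-comodule algebra, with coinvariants $\Bbbk[\hbar]/(\hbar^n)$.

We now identify $D$. The subalgebra $\Bbbk N_i$ is undeformed, and conjugation by $N_i$ preserves $M_i+\Bbbk\hbar$. Choose an $N_i$-equivariant lift $x\mapsto\tilde x\in x+\Bbbk\hbar$ of $M_i$. For $x$ of group degree $g$, the coaction sends $\tilde x$ to $\tilde x\otimes1+g\otimes x$.

It follows that $r(\tilde x)$ is coinvariant for each relation $r$ that is primitive in $T(M_i)$. So $r(\tilde x)=\lambda(r)\hbar^{\deg r}$ with $\lambda$ invariant, where we put $\lambda=0$ in degrees $\ge n$. This covers the relations of degrees two and three.

For $V_{5184}$ these values of $\lambda$ vanish, as in Lemma 7. The relation of degree six is primitive modulo the lower relations, so the same argument applies to it.

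We obtain a surjection
$$(\mathcal E_\lambda\#\Bbbk N_i)/(\hbar^n)\to D .$$
It is the identity modulo $\hbar$, and it is an isomorphism by dimension.

By Lemma 7, the deformation $D$ therefore extends to the next order. So its obstruction cocycle, the coefficient of $\hbar^n$ in (7), is a Hochschild coboundary with coefficients in $A_i$. Applying $\varepsilon$ shows that $\omega_n$ is a coboundary on $A_i$.

Hence every $\xi_n$ vanishes, and $H$ is a cocycle deformation of $A$. ∎
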